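\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rk}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\wri}{wr}

\begin{document}

\title{Foliation cycles and the adjunction inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the adjunction inequality of Seiberg--Witten theory applies to the invariant transverse measures of foliations of closed four-manifolds, with no hypothesis of tautness. The reason is topological: the homology class of a measure without atoms, if non-zero, is a limit of rescaled embedded surfaces which satisfy the adjunction formula asymptotically. Consequently, the set of classes carried by foliations with given Euler classes depends on the smooth structure.
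\end{abstract}
\maketitle

\section{Statement of results}

Let $X$ be a closed, connected, oriented four-manifold, and $\F$ a smooth foliation of $X$ by oriented surfaces. We study the homology classes carried by $\F$ in the sense of \cite{RS,Su}:

\begin{Defn}
An \emph{invariant measure} $\mu$ is a measure on the transversals to $\F$ which is finite on compact sets and preserved by holonomy. Integration along the leaves and then against $\mu$ defines a closed current, the \emph{foliation cycle}, whose class we write as $[\mu]\in H_2(X;\R)$. We call $\mu$ \emph{diffuse} if it has no atoms.
\end{Defn}

We identify $H_2(X;\R)$ with $H^2(X;\R)$, and fix a Euclidean norm on it. Put
\[ c(\F)=e(T\F)+e(N\F). \]
This is the first Chern class of any almost complex structure which makes the leaves holomorphic. For a closed, oriented, immersed surface $S$, put
\[ q(S)=\chi(S)+e(N_S)[S]. \]
If $S$ has only transverse double points, and $\#(S)$ is their signed count, then
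\begin{equation}\label{q}
q(S)=\chi(S)+[S]^2-2\,\#(S).
\end{equation}

A compact leaf $L$ satisfies the adjunction formula $q(L)=c(\F)\cdot[L]$. Gauge theory bounds $q$ from above on embedded surfaces, and so restricts the classes of compact leaves. The problem is whether it also restricts diffuse measures, for which there may be no closed surface to work with. This is a part of the question, raised by Scorpan \cite[\S1.2]{Sc}, of how foliations of four-manifolds are related to Seiberg--Witten theory. We solve it by finding the surfaces:

\begin{Thm}\label{main}
Let $\mu$ be a diffuse invariant measure with $[\mu]\neq 0$. For every $\epsilon>0$ there are a positive integer $k$ and a closed, connected, oriented, smoothly embedded surface $S\subset X$, with $[S]^2>0$, such that
\[ \Big\|\frac{[S]}{k}-[\mu]\Big\|<\epsilon,\qquad
   \Big|\frac{\chi(S)+[S]^2}{k}-c(\F)\cdot[\mu]\Big|<\epsilon. \]
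\end{Thm}

The proof uses no gauge theory. Replacing $k\mu$ by finitely many plaques, one can assemble a surface whose boundary consists of a fixed number of closed braids, each with $O(k)$ strands. These braids may have far more than $k$ negative crossings, while we can afford an error of only $o(k)$ in $q$. We show that the negative crossings are absorbed by $o(k)$ copies of the braid axis. The axes are supplied by parallel copies of an auxiliary closed surface, which can be made to meet the plaques positively with few exceptions. Each exception costs one handle, however many copies are used.

\begin{Thm}\label{adj}
Suppose that $b_2^+(X)>1$, and let $\kappa$ be a Seiberg--Witten basic class. Then every diffuse invariant measure of $\F$ satisfies
\begin{equation}\label{ineq}
e(T\F)\cdot[\mu]+e(N\F)\cdot[\mu]+\big|\kappa\cdot[\mu]\big|\leq 0.
\end{equation}
If $X$ has simple type, then \eqref{ineq} holds for every invariant measure.
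\end{Thm}

Simple type is needed only for compact leaves of negative self-intersection. A proof that it always holds has just been announced \cite{HLW}; we do not use this.

For compact leaves, \eqref{ineq} is the inequality of \cite{KM,MST,OS}. When there is a symplectic form which is positive on the leaves, it is a consequence of Taubes' existence theorem for holomorphic curves \cite{Ta3}. For diffuse measures of general foliations, the earlier constraints known to me are insensitive to the smooth structure. The main ones are Connes' inequality $e(T\F)\cdot[\mu]\leq 0$, valid in the absence of spherical leaves \cite{Co}, its refinements by bounded cohomology, and Hurder and Mitsumatsu's theorem that $[\mu]^2=0$ \cite{HM}. The closest relative of Theorem \ref{main} is Cattalani's approximation of closed positive currents by surfaces which are nearly holomorphic on average \cite{Ca}. That approximation controls area, whereas here we must control the genus of an embedding.

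\begin{Ex}
A closed two-form $\omega$ of constant rank two defines a foliation $\F=\ker\omega$ with a diffuse invariant measure. Theorem \ref{adj} reads
\[ |\kappa\cdot[\omega]|\leq -c(\F)\cdot[\omega]. \]
This is the inequality which Taubes proved for closed forms of rank four \cite{Ta2}.
\end{Ex}

\begin{Ex}
If $(X,\omega)$ is symplectic and $b_2^+>1$, then $c_1(X,\omega)$ is basic and $X$ has simple type \cite{Ta1,Ta3}. So $c(\F)\cdot[\mu]\leq c_1(X,\omega)\cdot[\mu]$ for all $\F$ and $\mu$, with equality when $\omega$ is positive on the leaves. Thus the symplectic Thom conjecture holds for foliation cycles in $X$: the symplectic ones minimise $-c(\F)\cdot[\mu]$ in their homology class.
\end{Ex}

\begin{Ex}
In an elliptic K3 surface, let $F$ be the fibre class, and $A$ the sum of $F$ and a section. Then $A^2=0$ and $A\cdot F=1$. The class $A$ is represented by a torus, and hence by a surface of genus two. By the closed leaf theorem in \cite[\S2]{Sc}, the latter is a leaf of a non-singular foliation with
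\begin{equation}\label{euler}
e(T\F)=12A-2F,\qquad e(N\F)=-12A.
\end{equation}
Indeed, these classes have product $24$, their sum is even and has square zero, and they take the values $-2$ and $0$ on $A$.

Knot surgery on a fibre, using the $(2,5)$ torus knot, gives a homeomorphic manifold $X'$ of simple type for which $4F$ is basic \cite{FS2}. Choose a homeomorphism which preserves $F$. By Thurston's theorem \cite{Th}, $X'$ also has foliations with Euler classes \eqref{euler}. For any of them, \eqref{ineq} gives $4|F\cdot[\mu]|\leq 2F\cdot[\mu]$, so that $F\cdot[\mu]=0$. Hence none has an invariant measure in the class $A$.
\end{Ex}

\begin{Rk}
Theorem \ref{main} equally transfers other linear bounds on $q$ to diffuse measures, for instance Kronheimer's bound in $S^1\times M^3$ \cite{Kr}. It does not bear on his conjecture in the opposite direction, that taut foliations give bounds for embedded surfaces (see \cite{Sc}). I do not know whether the theorem extends to diffuse closed positive currents of an arbitrary almost complex structure.
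\end{Rk}

\section{Braids in a polydisc}

Let $a_1,\dots,a_{n-1}$ be the standard generators of the braid group $B_n$, let $\wri(\beta)$ be the exponent sum, and let $\Theta_n$ be the full twist, which is central. A braid is \emph{positive} if it is a product of generators. It is \emph{simple} if, in addition, any two strands cross at most once. Each permutation is induced by a unique simple braid $u$, and $\Theta_nu^{-1}$ is positive \cite{Ga}.

A motion of $n$ points in the $(y_1,y_2)$-plane determines an element of $B_n$ once we order its initial and final points by $y_1$. We always take these points to be generic.

\subsection{Bounded braids}

\begin{Defn}
A braid $\beta\in B_n$ is \emph{$s$-bounded} if $\Theta_n^s\beta$ is positive. It is \emph{$d$-local} if, after at most $d$ strands are deleted, it becomes a side-by-side juxtaposition of braids with at most $d$ strands each.
\end{Defn}

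The bounds $s$ add under multiplication, and persist when strands are deleted. Call a motion \emph{rectilinear} if it preserves the $y_1$-coordinates of all the points, or the $y_2$-coordinates of all the points.

\begin{Lem}\label{bounded}
Let $f$ be a compactly supported diffeomorphism of $\R^2$. There is an integer $s$, independent of $n$, such that the image under $f$ of any rectilinear motion of $n$ points is $s$-bounded.
\end{Lem}

\begin{proof}
A motion preserving $y_1$ gives the trivial braid. One preserving $y_2$ is homotopic to the motion which slides the points linearly to the diagonal $y_1=y_2$, and from there linearly to their final positions. Each half is a simple braid or the inverse of one. So rectilinear motions are $2$-bounded.

Now $f$ is isotopic to the identity with compact support, so it is a finite composite of diffeomorphisms $C^1$-close to the identity. Each of these factors into two, one preserving $y_1$ and the other $y_2$. Use the linear isotopies of the factors. They give an isotopy from the identity to $f$ under which every configuration undergoes $m$ rectilinear motions, where $m$ depends only on $f$. The image under $f$ of a rectilinear motion is then homotopic to a succession of $2m+1$ rectilinear motions.
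\end{proof}

\subsection{Two fillings}

Regard the closure $\hat\beta$ as a link in $\partial D^2\times D^2$, inside the boundary of the polydisc $D^2\times D^2\subset\C^2$ with coordinates $(x,y)$. An \emph{axis} is a circle $\{x\}\times\partial D^2$.

\begin{Lem}\label{immersed}
The link $\hat\beta$ bounds an immersed surface $R$ in the polydisc with
\[ \chi(R)-2\,\#(R)=n-\wri(\beta). \]
The projection of $R$ to the $x$-disc is an orientation-preserving branched covering, and $R$ is holomorphic near the branch points.
\end{Lem}

\begin{proof}
Write $\beta$ as a product of $p$ letters $a_i$ and $r$ letters $a_i^{-2}$. Realise the former by branch points $x=y^2$, and the latter by negative double points $y=\pm\bar x$. Then $\chi(R)=n-p$, $\#(R)=-r$ and $\wri(\beta)=p-2r$.
\end{proof}

The union of $R$ with $v$ generic discs $\{x_j\}\times D^2$ has $nv$ further double points, all positive. The next result replaces this union by an embedded surface with the same value of $\chi-2\#$.

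\begin{Prop}\label{filling}
Let $\beta\in B_n$ be $s$-bounded and $d$-local, and let $v>2(s+1)d$. Then the union of $\hat\beta$ and $v$ axes bounds an oriented, embedded surface in the polydisc, with Euler characteristic
\[ n-\wri(\beta)+v-2nv, \]
each of whose components contains an axis.
\end{Prop}

\begin{proof}
Following Rudolph \cite{Ru}, call a braid \emph{quasipositive} if it is a product of conjugates of generators. Write $\alpha\succeq\alpha'$ if $\alpha\alpha'^{-1}$ is quasipositive. This relation is transitive, and invariant under multiplication on either side.

Let $L_m=a_{m-1}\cdots a_1^2\cdots a_{m-1}\in B_m$ be the braid in which the last strand encircles the others. Thus $L_1=1$ and $\Theta_m=L_1\cdots L_m$. Call a braid \emph{elementary} if it is a juxtaposition of braids $L_m^{-1}$, of any sizes.

{\bf 1.} We claim that a conjugate of $\beta$ is $\succeq e_1\cdots e_r$, where the $e_i$ are elementary and $r\leq 2(s+1)d$.

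Put $t=s+1$. Let $u$ be the simple braid with the same permutation as $\beta$. Then $\beta_0=\beta u^{-1}$ is pure and $t$-bounded, and $\beta\succeq\beta_0$. Moreover $\beta_0$ is $d$-local. For, on deleting the exceptional strands from $u$, we get the simple braid of a permutation which preserves the blocks, and this is a juxtaposition.

In a diagram of the positive braid $\Theta_n^t\beta_0$, change crossings so that the exceptional strands pass over the others. This lowers the braid with respect to $\succeq$. The result is conjugate to the juxtaposition of $\Theta_{n'}^t\beta'$ with a positive braid, where $\beta'\in B_{n'}$ is $\beta_0$ with its exceptional strands deleted. So a conjugate of $\beta_0$ is
\[ \succeq\ (\Theta_n^{-1}\Theta_{n'})^t\,\beta'. \]
Here $\Theta_n^{-1}\Theta_{n'}=(L_{n'+1}\cdots L_n)^{-1}$ is a product of at most $d$ elementary braids. Each block of $\beta'$ is $t$-bounded, so it is $\succeq\Theta_m^{-t}$, where $m\leq d$ is its size. The juxtaposition of the braids $\Theta_m^{-1}$ is again a product of at most $d$ elementary braids. The claim follows.

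{\bf 2.} If $e\in B_n$ is elementary, then $eL_{n+1}\in B_{n+1}$ is quasipositive. For a single block, this is the identity
\[ L_m^{-1}L_{m+1}=(L_m^{-1}a_mL_m)\,a_m. \]
In general, write the loop described by the last point as a product of loops, one round each block of $e$. The corresponding factors of $L_{n+1}$ commute with every braid supported in a block. We may therefore pair each factor with its block and apply the identity.

{\bf 3.} Let $D$ be a disc holding the first $n$ of $n+v$ points. Let $\Lambda\in B_{n+v}$ carry the other $v$ points together once round $D$, without twisting them about one another. An axis of $\hat\beta$ is isotopic to an extra strand encircling the others, and parallel axes are unlinked. Hence our link is the closure of $\beta\Lambda$.

Moving the new points one at a time, we have $\Lambda=A_1\cdots A_v$. Each $A_j$ commutes with $B_n$, and is the image of $L_{n+1}$ under a geometric embedding $B_{n+1}\to B_{n+v}$ which extends that of $B_n$. By Step 2,
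\[ e_1\cdots e_rA_1\cdots A_r=(e_1A_1)\cdots(e_rA_r) \]
is quasipositive. By Step 1, so is $\beta A_1\cdots A_r$. Therefore
\[ \beta\Lambda=(\beta A_1\cdots A_r)\,A_{r+1}\cdots A_v \]
is a product of $\wri(\beta)+2nv$ conjugates of generators.

Such a factorisation gives an embedded surface made from $n+v$ discs and one band for each factor \cite{Ru}. Its Euler characteristic is as stated. Since $v>r$, the bands of $A_v$ occur, and they join each of the first $n$ discs to the last. So every component contains one of the last $v$ discs, and hence an axis.
\end{proof}

\section{Comparison arguments for invariant measures}

From now until Section \ref{last}, $\mu$ is diffuse. We shall use the theorem of Hurder and Mitsumatsu \cite{HM}:
\begin{equation}\label{HM}
[\mu]\cdot[\mu']=0\quad\text{for any two diffuse invariant measures of $\F$.}
\end{equation}

\subsection{Triangulations}

By Thurston's jiggling lemma \cite[\S5]{Th} (see also \cite{Fo}), $X$ has arbitrarily fine smooth triangulations whose simplices have bounded shape and are uniformly in general position with respect to $\F$. Fix a sufficiently fine one. Each simplex then lies in a foliation chart, whose transverse coordinate $y$ is $C^1$-close, on that simplex, to a generic affine map to $\R^2$. In particular:
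\begin{enumerate}
\item each $2$-simplex $\sigma$ is a transversal, embedded in $\R^2$ by $y$; we orient it by $N\F$;
\item the leaves which miss the $1$-skeleton meet the $3$-simplices in arcs and the $4$-simplices in polygons;
\item the arcs crossing a $3$-simplex from one open face $\sigma$ to another $\sigma'$, if there are any, are parametrised by the interior $O$ of a smoothly embedded triangle.
\end{enumerate}
We call $O$ a \emph{gate}, and regard it as a subset both of $\sigma$ and of $\sigma'$. By (2), on a leaf which misses the $1$-skeleton, any two points of the $2$-skeleton are joined by a chain of gates.

Move the triangulation by a small diffeomorphism, chosen from a finite-dimensional family whose infinitesimal generators span $TX$. A given plaque misses the $1$-skeleton for almost every choice. By Fubini's theorem, we may assume that the leaves which meet the $1$-skeleton form a $\mu$-null set. We ignore those leaves.

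Put $|\mu|=\sum_\sigma\mu(\sigma)$. For a simplicial cycle $b=\sum m_\sigma\sigma$ we have
\[ b\cdot[\mu]=\sum m_\sigma\,\mu(\sigma). \]
If $W$ is a Borel union of leaves, write $\mu_W$ for the restriction of $\mu$ to $W$.

\subsection{A positive class}

\begin{Lem}\label{positive}
Suppose that $[\mu]\neq0$. There is a non-zero invariant measure $\nu\leq\mu$, with $[\nu]$ as close to $[\mu]$ as we please, and an integral class $b$, such that $b^2>0$ and
\[ b\cdot[\nu_W]\geq 2|\nu_W|\quad\text{for every $W$.} \]
\end{Lem}

\begin{proof}
The measurable functions $u$ with $0\leq u\leq1$ which are constant on leaves form a weakly compact, convex subset of $L^2(\bigsqcup\sigma,\mu)$. For $M$ large, choose $u$ to minimise the weakly continuous function
\[ |u\mu|+M\,\big\|[u\mu]-[\mu]\big\|^2, \]
and put $\nu=u\mu$. Comparison with $u=1$ gives $\|[\nu]-[\mu]\|^2\leq|\mu|/M$. In particular $\nu\neq0$. Comparison with $(1-t1_W)u$, as $t$ decreases to $0$, gives
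\[ 2M\,\big\langle[\mu]-[\nu],[\nu_W]\big\rangle\geq|\nu_W|. \]
So there is a real class $b_0$ with $b_0\cdot[\nu_W]\geq|\nu_W|$ for all $W$.

Let $b=Nb_0+N'[\nu]+z$ be an integral class nearest to $Nb_0+N'[\nu]$. The error $z$ is bounded independently of $N$ and $N'$, so $|z\cdot[\nu_W]|\leq C|\nu_W|$ for a constant $C$. Take $N=C+2$. By \eqref{HM}, $b\cdot[\nu_W]\geq2|\nu_W|$, and
\[ b^2=(Nb_0+z)^2+2N'(Nb_0+z)\cdot[\nu]\geq(Nb_0+z)^2+4N'|\nu|. \]
This is positive for large $N'$.
\end{proof}

\subsection{Matching along the leaves}

The following is a form of E.~Hopf's comparison argument in ergodic theory.

\begin{Lem}\label{matching}
Let $P_+$ and $P_-$ be finite disjoint unions of copies of open $2$-simplices, with $\mu(P_+\cap W)\geq\mu(P_-\cap W)$ for every $W$. Given $\delta>0$, there are finitely many disjoint closed round discs $V_i\subset P_-$ such that
\begin{enumerate}
\item $\mu(P_-\setminus\bigcup\operatorname{int}V_i)<\delta$;
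\item each $V_i$ is carried by a chain of gates to a disc $V_i'\subset P_+$, its successive images being disjoint;
\item the discs $V_i'$ are disjoint.
\end{enumerate}
\end{Lem}

\begin{proof}
List the partial maps $h_1,h_2,\dots$ from $P_-$ to $P_+$ defined by chains of gates. Restrict each to the open set where its chain visits no point twice. At the $j$th stage, match $p$ with $h_j(p)$ whenever both are still unmatched. This defines a measure-preserving partial bijection.

No leaf contains both an unmatched point of $P_-$ and an unmatched point of $P_+$. Let $W$ be the union of the leaves through unmatched points of $P_-$. All of $P_+\cap W$ is matched, so the hypothesis shows that almost all of $P_-$ is matched.

Keep finitely many stages, and a compact subset of the set matched at each, losing measure less than $\delta/2$. These compact sets are disjoint, and so are their images. By the Vitali--Besicovitch covering theorem, finitely many disjoint, arbitrarily small discs with null boundaries cover them up to measure less than $\delta/2$. Small enough discs satisfy (2) and (3).
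\end{proof}

\section{Proof of Theorem \ref{main}}

Replacing $\mu$ by the measure $\nu$ of Lemma \ref{positive}, we may assume that there is an integral simplicial cycle $b=\sum m_\sigma\sigma$ with
\begin{equation}\label{b}
b^2>0,\qquad b\cdot[\mu_W]\geq2|\mu_W|\quad\text{for every $W$.}
\end{equation}
Set aside one copy of each $\sigma$. The remaining chain $\sum(m_\sigma-1)\sigma$ consists of positive copies $P_+$ and negative copies $P_-$, and
\[ \mu(P_+\cap W)-\mu(P_-\cap W)=b\cdot[\mu_W]-|\mu_W|\geq0. \]
Fix $\delta>0$ and choose discs $V_i$ by Lemma \ref{matching}. Perturb them so that, for $i\neq j$, the images of $\partial V_i$ and $\partial V_j$ along their chains are transverse.

All these choices now stay fixed while $k\to\infty$. We first build an immersed surface $\Sigma$ approximating $k\mu$, then an embedded surface $B$ in the class $b$, and finally combine $\Sigma$ with $o(k)$ copies of $B$.

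\subsection{The approximating surface}

We begin as in the theory of normal surfaces.

{\bf 1.} The \emph{type} of a level set of $y$ in a $4$-simplex is the set of gates through which it passes. Each type $t$ occurs on an open set of values of $y$, of measure $\mu(t)$ say. For each gate $O$, and each of the two adjacent $4$-simplices, the numbers $\mu(t)$ for the types passing through $O$ add up to $\mu(O)$.

By Dirichlet's approximation theorem, there is a sequence of integers $k\to\infty$ along which every $k\mu(t)$ is within $o(1)$ of an integer $n(t)\geq0$. Restrict $k$ to this sequence. For large $k$, the sums of the $n(t)$ on the two sides of each gate are equal. Choose $n(t)$ generic level sets of type $t$, so that their counting measure, divided by $k$, converges weakly to the restriction of $\mu$ to that type.

{\bf 2.} In each gate $O$ we now have two configurations, one from each side. They have the same cardinality, and the same limiting distribution $\mu|_O$. So there is a bijection between them for which the sum of the distances is $o(k)$.

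Identify the closure of $O$, once and for all, with the triangle $\{y_1,y_2\geq0,\ y_1+y_2\leq1\}$. Move each point $p$ to its partner $p'$ by the route
\[ (p_1,p_2)\to(\min(p_1,p_1'),p_2)\to(\min(p_1,p_1'),p_2')\to(p_1',p_2'), \]
all points making each of the three moves simultaneously. The points stay in $O$, and by genericity they do not collide. This motion consists of three rectilinear motions, and the total length of its tracks is $o(k)$.

{\bf 3.} Thicken the triangulation to a handle decomposition. Take the union $N_1$ of the $0$- and $1$-handles so thin that it misses the chosen level sets, and also the arcs of leaves lying over the tracks and over the images of the $V_i$. Put $\sigma^\circ=\sigma\setminus\operatorname{int}N_1$. The $2$-handle of $\sigma$ is a thin product $D^2(2)\times\sigma^\circ$, with the discs $D^2(2)\times\{y\}$ lying in leaves. We divide it into the polydisc $H_\sigma=D^2(1)\times\sigma^\circ$ and a \emph{collar}.

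For each gate $O$, the corresponding $3$-handle contains a box
\[ [0,1]\times[-1,1]\times O', \]
where $O'$ is a large compact part of $O$. The first two factors lie along the leaves. The first runs between two $2$-handles, and the second between the two $4$-handles. Choose the product structures to be compatible where they meet.

In the $4$-handles take the chosen level sets. In each box take the product of $[0,1]$ with the graph of the motion from Step 2, parametrised smoothly by $[-1,1]$. These pieces form an embedded surface. Its boundary is a closed braid $\hat\beta_\sigma\subset\partial D^2(2)\times\sigma^\circ$ for each $\sigma$, with
\[ n_\sigma=k\mu(\sigma)+o(1) \]
strands. Extend the surface radially across the collars, and fill it in each $H_\sigma$ by Lemma \ref{immersed}. Call the resulting closed, immersed surface $\Sigma$.

\begin{Lem}\label{Sigma}
We have $[\Sigma]=k[\mu]+o(1)$ and $q(\Sigma)=c(\F)\cdot[\Sigma]$. The braids $\beta_\sigma$ are $s$-bounded and $d$-local, with $s$ independent of $k$ and $d=o(k)$.
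\end{Lem}

\begin{proof}
The surface misses the $1$-skeleton and has intersection number $n_\sigma$ with $\sigma$. This gives its class.

Choose a complement $N$ to $T\F$ which is tangent to the last factor in each box and each $2$-handle. Choose an almost complex structure $J$, standard on the $H_\sigma$, for which $T\F$ and $N$ are complex. Away from the branch points, $T\Sigma$ projects positively to $T\F$ along $N$. Near them, it is complex. Hence $T\Sigma$ is nowhere a negatively oriented complex line. So along $\Sigma$, for a Hermitian metric, $J$ is nowhere opposite to the orthogonal complex structure which makes $T\Sigma$ complex, and the two are homotopic. Comparing first Chern numbers gives $q(\Sigma)=c(\F)\cdot[\Sigma]$.

Since $\mu$ has no atoms, only countably many lines in $\sigma\subset\R^2$ have positive measure. Rotate the coordinates so that all vertical lines are null.

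The braid $\beta_\sigma$ is the product of the motions in the gates contained in $\sigma$. Motions in different gates of one $3$-simplex have disjoint supports, and can be performed in turn. The parametrisation of each gate by the standard triangle extends to a compactly supported diffeomorphism of $\R^2$. In the resulting coordinates each of the three moves is rectilinear, the points outside the gate being at rest. Lemma \ref{bounded} therefore gives a bound $s$ independent of $k$.

Given $\theta>0$, cut $\sigma$ by finitely many vertical lines into strips of measure less than $\theta$. A strand which meets one of the lines either starts within distance $\eta$ of them or has length at least $\eta$. For small $\eta$ and large $k$, there are fewer than $\theta k/2$ of the first kind. There are $o(k)$ of the second. Delete all these strands. Each of the others stays in one strip, and each strip holds fewer than $\theta k$ of them. So $\beta_\sigma$ is $\theta k$-local for large $k$.
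\end{proof}

\subsection{The auxiliary surface}

\begin{Lem}\label{B}
There is a connected, embedded surface $B$ in the class $b$ such that
\begin{enumerate}
\item $q(B)$ is independent of $k$;
\item $B\cap H_\sigma$ is the positively oriented core $\{0\}\times\sigma^\circ$, for every $\sigma$;
\item outside the $H_\sigma$, it meets $\Sigma$ transversely, with at most $\delta k+o(k)$ negative intersections.
\end{enumerate}
\end{Lem}

\begin{proof}
Start with the cores. Realise each copy of $\sigma$ in $P_\pm$ as a disc $\{x\}\times\sigma^\circ$ in the collar, with the appropriate orientation. Take $x$ in a sector belonging to a $4$-simplex, where the strands are at rest. The boundaries of all these discs form a link in $\partial N_1$. It is null-homologous, since $b$ is a cycle and $H_1(\partial N_1)\cong H_1(N_1)$. Cap it with a connected Seifert surface pushed into $N_1$. As $H_2(N_1)=0$, the resulting closed surface represents $b$.

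For each $i$, remove $V_i$ and $V_i'$, and insert the annulus swept out by $\partial V_i$ along its chain of gates. In a box, the annulus is the product of a segment $[0,1]\times\{t\}$ with the image of $\partial V_i$; we use a different $t$ for each passage. In a collar, it is the product of that image with an arc in $D^2(2)\setminus D^2(1)$. Take these arcs in general position, with interiors avoiding the points $x$ above. Since $V_i$ and $V_i'$ have opposite orientations, this is an oriented surgery, and it preserves the homology class.

The only double points occur in the collars, where two arcs cross and the corresponding circles cross. Resolve them, whatever their signs. This gives $B$, and (2) holds. As $k$ varies, the handles become thinner, but the link in $\partial N_1$, the number of annuli and the number of double points do not change. So we can arrange (1).

The discs in $P_+$ meet $\Sigma$ positively. By Lemma \ref{matching}(1) and weak convergence, what remains of $P_-$ meets it in at most $\delta k+o(k)$ points. For generic choices the annuli miss $\Sigma$ in the boxes. In the collars, they meet it a bounded number of times for each occasion on which a track crosses an image of $\partial V_i$.

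To count those occasions, let the radius of $V_i$ vary in a fixed interval, so short that the preceding conditions persist. By the coarea formula, the integral of the number of crossings over this interval is at most a constant times the total length of the tracks, which is $o(k)$. For each $k$ we can therefore choose radii for which the crossings are transverse and number $o(k)$. This proves (3).
\end{proof}

\subsection{Removing the double points}

Outside the polydiscs, the algebraic intersection number of $\Sigma$ and $B$ is
\[ b\cdot[\Sigma]-\sum n_\sigma=k\,(b\cdot[\mu]-|\mu|)+o(1), \]
which is positive by \eqref{b}. So we can pair each negative intersection point there with a different positive one. Join the pairs by disjoint arcs in the connected surface $B\setminus\bigcup H_\sigma$, avoiding the other intersection points. Add a thin tube to $\Sigma$ along each arc. We get a surface $\Sigma'$, homologous to $\Sigma$, which is embedded outside the polydiscs and meets $B$ only positively there. Each tube lowers $q$ by $2$, so
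\begin{equation}\label{tubes}
|q(\Sigma')-q(\Sigma)|\leq2\delta k+o(k).
\end{equation}

Put $v=2(s+1)d+1$, which is $o(k)$ by Lemma \ref{Sigma}. Since $B$ is connected and $b^2>0$, its normal bundle has a section whose zeros are all positive, and which is constant and non-zero over the cores. Take $v$ distinct small multiples of this section and perturb them near the zeros. We get copies $B_1,\dots,B_v$ of $B$ which meet one another in positive double points, outside the polydiscs. Take them close enough to $B$ to pass through all the tubes.

Every double point of $\Sigma'\cup B_1\cup\dots\cup B_v$ outside the polydiscs is positive. Resolve these points; by \eqref{q}, this does not change $q$. Inside $H_\sigma$, the surface consists of the filling from Lemma \ref{immersed} and $v$ discs spanning axes. Replace it by the embedded surface of Proposition \ref{filling}. This changes neither the homology class nor $\chi-2\#$, so it too preserves $q$.

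The surface is now embedded. Every component of $\Sigma'\setminus\bigcup H_\sigma$ has boundary on some polydisc, where it has been joined to one of the $B_j$. So there are at most $v$ components. Connect them by fewer than $v$ tubes, and call the result $S$. By Lemmas \ref{Sigma} and \ref{B}, and \eqref{tubes},
\begin{gather*}
[S]=k[\mu]+vb+o(1),\\
\big|q(S)-k\,c(\F)\cdot[\mu]\big|\leq2\delta k+v\,(|q(B)|+2)+o(k)=2\delta k+o(k).
\end{gather*}
Finally, $[\mu]^2=0$ by \eqref{HM}, so
\[ [S]^2=2kv\,b\cdot[\mu]+v^2b^2+o(k), \]
which is positive for large $k$ by \eqref{b}. Taking $\delta$ small and then $k$ large proves the theorem. \qed

\section{The adjunction inequality}\label{last}

We recall what is known for surfaces. Suppose that $b_2^+(X)>1$ and that $\kappa$ is a basic class. Let $S\subset X$ be closed, connected, oriented and embedded.

{\bf (a)} If $S$ has positive genus and $[S]^2\geq0$, then $q(S)+|\kappa\cdot[S]|\leq0$ \cite{KM,MST}.

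{\bf (b)} If $X$ has simple type, the same holds when $S$ has positive genus and $[S]^2<0$ \cite[Cor.~1.7]{OS}.

{\bf (c)} If $[S]$ is non-zero in real homology and $[S]^2\geq0$, then $S$ is not a sphere \cite{FS1}.

\begin{proof}[Proof of Theorem \ref{adj}]
Suppose that $\mu$ is diffuse. If $[\mu]=0$ there is nothing to prove. Otherwise, (a) and (c) apply to the surfaces of Theorem \ref{main}. Divide by $k$ and let $\epsilon\to0$ to obtain \eqref{ineq}.

In general, a leaf carrying an atom meets each compact transversal finitely often, and so is compact. Thus $\mu$ is the sum of a diffuse measure and a convergent positive combination of compact leaves. The left-hand side of \eqref{ineq} is continuous, positively homogeneous and subadditive in $[\mu]$, so it remains to treat one compact leaf $L$.

The normal bundle of $L$ is flat. If $L$ were a sphere, we would have $[L]^2=0$ and $c(\F)\cdot[L]=2$, contrary to (c). Hence (a) or (b) applies. Since $q(L)=c(\F)\cdot[L]$, this gives \eqref{ineq}.
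\end{proof}

\end{document}
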